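\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kb}{\overline{k}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}

\newtheorem{theorem}{Theorem}
\newtheorem{coroll}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Chevalley--Warning Theorems with Local Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Over a finite field, a form whose degree is smaller than its number of
variables always has a non-trivial zero. Artin expected the same over
$p$-adic fields and totally imaginary number fields, with the degree
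replaced by its square. We shall prove results of this kind, with the
optimal number of variables, for algebraic numbers subject to finitely
many local conditions.

Let $f_1,\ldots,f_r\in k[x_1,\ldots,x_n]$ be forms of positive degrees
$d_1,\ldots,d_r$ over a field $k$. We write $X\subseteq\A^n$ for their zero
locus, and set
\[d=d_1+\ldots+d_r,\qquad e=d_1^2+\ldots+d_r^2.\]
When $k=\F_q$ and $n>d$, Chevalley \cite{Chev} found a non-trivial zero,
and Warning \cite{Warn} found at least $q^{n-d}$ zeros. Ax and Kochen
\cite{AK} showed that $n>e$ suffices over $p$-adic fields once $p$ is large
in terms of the degrees. Some restriction on $p$ is needed, by work of
Terjanian \cite{Ter} and of Arkhipov and Karatsuba \cite{ArKa}. Over the
reals $n>r$ suffices if the degrees are odd, see Lang \cite{Lang}. Over
number fields the range $n>e$ is out of reach in general, although
\cite{BBGW} and \cite{KY} contain recent work in degrees 3 and 2.

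Now let $k$ be a number field and $S$ a finite set of places, and let $k^S$
be the maximal extension of $k$ in which the places of $S$ split
completely. For $k=\Q$ the basic examples are the totally real numbers and
the totally $p$-adic numbers. A theorem of Moret-Bailly \cite{MB} states
that a smooth absolutely irreducible variety over $k$ has a point over
$k^S$ as soon as it has a point over $k_v$ for each $v\in S$. Thus the local
results above carry over to $k^S$ for non-singular complete intersections.
For general forms this local-to-global principle is false, however many
variables there are. None the less we have the following.

\begin{theorem}\label{global}
There is a constant $p_0=p_0(d_1,\ldots,d_r)$ with the following property.
Let $k$ be a number field and $S$ a finite set of places. Suppose that the
finite places in $S$ lie over primes $p>p_0$, and that the $d_i$ are all odd
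if $S$ contains a real place.
\begin{enumerate}
\item[(i)] If $n>e$ then the forms have a non-trivial common zero over
$k^S$. Indeed the Zariski closure of $X(k^S)$ has dimension at least $n-e$.
\item[(ii)] If $S$ consists of real places, the same holds with $d$ in place
of $e$.
\end{enumerate}
\end{theorem}

In particular Artin's conjecture holds in any given degree over the totally
$p$-adic numbers for all large $p$, and every rational form of odd degree
$d$ in more than $d$ variables has a non-trivial totally real zero.

Some examples will show what is involved. If $v\in S$ is finite, let $N$ be
the norm form of an extension of degree $d$ in which $v$ is inert, and let
$\pi\in k$ be a uniformizer at $v$. Then
\[N(\x_1)+\pi N(\x_2)+\ldots+\pi^{d-1}N(\x_d)\]
has $d^2$ variables and only the trivial zero over $k_v$, and hence over
$k^S$. For odd $d$ the polynomial $T^d-2$ is irreducible over the totally
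real numbers, which gives a norm form in $d$ variables with no non-trivial
totally real zero. So neither part of the theorem can be improved. Next, the
sextic form
\[(x_1^2+\ldots+x_n^2)^3-2x_1^6\]
has non-singular real zeros for every $n\ge 2$, but no non-trivial totally
real zero. Its real zeros lie on a component which is not defined over a
totally real field.

The problem is therefore to find a single absolutely irreducible subvariety
of $X$, defined over $k$, which has non-singular local points at all the
relevant places. We can do this over any ground field of characteristic
zero. Call a field {\em of type $p$} if it has a henselian valuation whose
value group is elementarily equivalent to $\Z$ and whose residue field is
finite of characteristic $p$. Finite extensions of $\Q_p$ are examples.

\begin{theorem}\label{core}
There is a constant $p_0=p_0(d_1,\ldots,d_r)$ such that, if $k$ has
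characteristic zero and $n>e$, then $X\setminus\{\mathbf{0}\}$ contains a
smooth absolutely irreducible locally closed subvariety $U$, defined over
$k$ and of dimension at least $n-e$, with the following properties.
\begin{enumerate}
\item[(i)] $U$ has a point in every extension of $k$ of type $p$, for every
$p>p_0$.
\item[(ii)] If the $d_i$ are odd, $U$ has a point in every real closed
extension of $k$.
\end{enumerate}
\end{theorem}

The argument rests on a geometric form of the theorems of Chevalley and
Warning. By a {\em cone} we mean a Zariski closed subset of affine space
which is stable under scalar multiplication.

\begin{theorem}\label{geom}
Let $k$ be a perfect field, let $\ell$ be a prime dividing none of the
$d_i$, and suppose that $n>d$. Then $X$ contains an absolutely irreducible
cone $Y$, defined over $k$ and of dimension at least $n-d$, in which the
points of degree prime to $\ell$ over $k$ are Zariski dense.
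\end{theorem}

The closest earlier result is due to Koll\'ar \cite{Kol}. Answering a
question of Ax \cite{Ax} in characteristic zero, he showed that a projective
hypersurface with $n>d$ contains an absolutely irreducible subvariety over
$k$. Hogadi and Xu \cite{HX} showed that this may be taken rationally
connected. For cases in positive characteristic see Denef, Jarden and Lewis
\cite{DJL}, Starr \cite{Starr} and Wittenberg \cite{Wit}. These results do
not provide real or $p$-adic points on the subvariety, and that is our main
concern here. Our proof happens to be independent of the characteristic. In
the case of forms over $\F_q$ it gives the geometric derivation of the
dimension bound $n-d$ for which Heath-Brown \cite{HB} asked.

A field is {\em pseudo algebraically closed} if every absolutely irreducible
variety over it has a rational point. It is {\em pseudo real closed}, or
{\em pseudo $p$-adically closed}, if it has characteristic zero and this
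holds for the smooth varieties which have a point in every real closure, or
in every $p$-adic closure, respectively. Theorem \ref{geom} with $\ell=2$
and Theorem \ref{core} give the following at once.

\begin{coroll}
Over a pseudo real closed field, forms of odd degrees in $n>d$ variables
have a non-trivial common zero. Over a pseudo $p$-adically closed field with
$p>p_0$, the same is true of forms of any degrees in $n>e$ variables.
\end{coroll}

We should be clear about the limits of these results. They do not produce
zeros in the number field $k$ itself. Moreover $p_0$ comes from a
compactness argument, and we give no estimate for it.

Several ideas below have earlier sources. The use of Tsen's argument on a
curve in a parameter space occurs in \cite{DJL} and \cite{Starr}, see also
\cite{GHMS}. In our version the curve has prescribed Laurent expansions at
finitely many points. The proof of Theorem \ref{geom} is modelled on the
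theory of minimal log canonical centres, and on the description of log
canonical thresholds by spaces of arcs due to Musta\c{t}\u{a}, see
\cite{ELM}. Lemma \ref{collide} is an elementary counterpart of an
inequality of Xu and Zhuang \cite{XZ}. We use no results from that theory.

\section{Proofs}

Two standard facts will be used repeatedly. Let $U$ be a smooth variety,
irreducible over $k$. Firstly, if $U$ has a point over a field $E$ which is
real closed, or henselian for a non-trivial valuation, then so does every
non-empty open subset of $U$. Secondly, if $U$ has a point over a regular
extension of $k$, then $U$ is absolutely irreducible.

We also need the theorem of Greenberg \cite{Gr}, in the following form.
Given a field $K$ and a finite system of polynomial equations over $K[[t]]$,
there is an integer $A\ge1$ such that, for all $j\ge 1$, any solution modulo
$t^{Aj}$ is congruent modulo $t^j$ to a solution in $K[[t]]$.

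Theorem \ref{global} follows quickly from the other two. For part (i) we
apply Moret-Bailly's theorem to each non-empty open subset of the variety
$U$ in Theorem \ref{core}. For part (ii) we use instead the smooth locus of
the cone $Y$ in Theorem \ref{geom}, with $\ell=2$. This has a point of odd
degree, and hence a point at every real place.
\bigskip

We deduce Theorem \ref{core} from a version in residue characteristic zero.
Call a field {\em of type $0$} if it has a henselian valuation whose value
group is elementarily equivalent to $\Z$ and whose residue field is pseudo
algebraically closed of characteristic zero.

\begin{lemma}\label{zero}
Suppose that $k$ has characteristic zero and that $n>e$. Then
$X\setminus\{\mathbf{0}\}$ contains a smooth absolutely irreducible locally
closed subvariety over $k$ which has a point in every extension of type $0$,
and also, if the $d_i$ are odd, in every real closed extension.
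\end{lemma}

Consider first the case $n=e+1$ of Theorem \ref{core}, ignoring the
assertion about the dimension. If this were false, then for each positive
integer $\nu$ there would be a field $k_\nu$ and a zero locus $X_\nu$ for
which the value $p_0=\nu$ fails. Take an ultraproduct with respect to a
non-principal ultrafilter, and let $U$ be the variety which Lemma \ref{zero}
gives for the resulting system. Representatives for the coefficients
defining $U$ produce varieties $U_\nu$ over $k_\nu$. For almost all $\nu$
these are smooth, absolutely irreducible and contained in
$X_\nu\setminus\{\mathbf{0}\}$, since these are constructible conditions on
the coefficients. Hence there are extensions $E_\nu$ of $k_\nu$ with
$U_\nu(E_\nu)$ empty. Here either almost all the $E_\nu$ are of type
$p_\nu>\nu$, or the $d_i$ are odd and almost all the $E_\nu$ are real closed.
In the first case their ultraproduct $E$ is of type $0$, by the Lang--Weil
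bound \cite{LW}, and in the second it is real closed. Since $U(E)$ is empty
we have a contradiction.

Now take any $n>e$, keeping the same $p_0$. Partition
$X\setminus\{\mathbf{0}\}$ into finitely many smooth locally closed
subvarieties, irreducible over $k$ and stable under non-zero scalars. We call
these {\em strata}, and say that a stratum is {\em good} if it is absolutely
irreducible and satisfies (i) and (ii). Suppose that all good strata have
dimension below $n-e$. Then some vector subspace of dimension $e+1$, defined
over $k$, misses all of them. The case already treated gives a variety $U'$
inside this subspace. The stratum containing the generic point of $U'$ is
good, by the two facts above, and it meets the subspace. This contradiction
completes the deduction of Theorem \ref{core}.
\bigskip

We next prove Lemma \ref{zero}, assuming Theorem \ref{geom}. The plan is to
exhibit a purely transcendental extension $L$ of $k$ as a function field in
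one variable over a field $F$, in such a way that each unwanted stratum lacks
points at some place of $L$. Tsen's argument then converts our system into
one over $F$ to which Theorem \ref{geom} applies.

We may replace $k$ by the subfield generated by the coefficients of the
forms. Partition $X\setminus\{\mathbf{0}\}$ into strata as before. Let
$U_1,\ldots,U_s$ be those strata which fail to have a point in some extension
of type $0$, and let $E_1,\ldots,E_s$ be such extensions. By Hironaka's
theorem $U_j$ is a dense open subset of a smooth projective variety $W_j$
over $k$. Then $W_j(E_j)$ is also empty.

Write $k$ as the function field of an integral affine $\Q$-variety $B$ which
has an \'etale map $\phi:B\rightarrow\A^b$. Shrinking $B$, we may suppose
that the $W_j$ are defined by forms whose coefficients are regular on $B$.
For a point $\beta$ of $B$ over any field, let $W_{j,\beta}$ be the
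projective scheme obtained by evaluating the coefficients at $\beta$. The
statement
\begin{center}
``there is a point $\beta$ of $B$ for which $W_{j,\beta}$ has no point''
\end{center}
is a first-order sentence which holds in $E_j$. Let $\kappa_j$ be an
uncountable elementary extension of the residue field of $E_j$, so that
$\kappa_j$ is again pseudo algebraically closed. By the Ax--Kochen--Ershov
theorem, the theory of a henselian field of residue characteristic zero is
determined by those of its residue field and value group. Our sentence
therefore holds in $\kappa_j((\pi))$, for a point $\beta_j$ say.

After clearing denominators, Greenberg's theorem shows that the equations
for $W_{j,\beta_j}$ have no primitive solution modulo some power of $\pi$.
Thus $W_{j,\beta}$ has no point over $\kappa_j((\pi))$ for any $\beta$
sufficiently close to $\beta_j$. Since $\phi$ is \'etale it is an open map on
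$\kappa_j((\pi))$-points. Hence there are an integer $M\ge 1$ and vectors of
Laurent polynomials $\w_j\in\kappa_j[\pi,\pi^{-1}]^b$ with the following
property.
\begin{quote}
$(*)$ Every vector in $\w_j+\pi^M\kappa_j[[\pi]]^b$ takes the form
$\phi(\beta)$, for a point $\beta\in B(\kappa_j((\pi)))$ such that
$W_{j,\beta}$ has no point over $\kappa_j((\pi))$.
\end{quote}

Let $F_0=\Q(\bu)$, where $\bu$ is a sufficiently long finite list of
indeterminates. For each $j$ we embed $F_0$ in $\kappa_j$ so that the
finitely many coefficients of $\w_j$ are algebraic over $F_0$. They then
generate an extension $F_0(\theta_j)\subseteq\kappa_j$. By adding integers to
the $\theta_j$ we may arrange that their minimal polynomials
$h_j\in F_0[t]$ are distinct. The substitution $t\mapsto\theta_j+\pi$
identifies the $h_j$-adic completion of $F_0(t)$ with
$F_0(\theta_j)((\pi))$. By weak approximation there is therefore a vector
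$\w_0\in F_0(t)^b$ whose image is congruent to $\w_j$ modulo $\pi^M$ for every
$j$.

We now take further indeterminates $\mathbf{z}=(z_1,\ldots,z_b)$ and put
\[F=F_0(\mathbf{z}),\qquad \w=\w_0+(h_1\cdots h_s)^M\mathbf{z}.\]
Extend each embedding $F_0\rightarrow\kappa_j$ to $F$. With
$t\mapsto\theta_j+\pi$ this gives embeddings
$\iota_j:F(t)\rightarrow\kappa_j((\pi))$ such that
\[\iota_j(F)\subseteq\kappa_j\quad\mbox{and}\quad
\iota_j(\w)\equiv\w_j\pmod{\pi^M}.\]
We have $F(t)=\Q(\w,\bu,t)$, and these generators are algebraically
independent. If we identify $\w$ with the coordinates of $\phi$ then $k$
becomes a finite extension of $\Q(\w)$, and
\[L:=k(\bu,t)=k\otimes_{\Q(\w)}F(t)\]
is a finite extension of $F(t)$. Apply $(*)$ to $\iota_j(\w)$. The coordinates
of this vector are algebraically independent, so that the resulting point
$\beta$ defines an embedding of $k$, which agrees with $\iota_j$ on $\Q(\w)$.
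Thus $\iota_j$ extends to $L$. When $\kappa_j((\pi))$ is regarded as an
extension of $k$ in this way we have
\begin{equation}\label{empty}
U_j(\kappa_j((\pi)))=\emptyset.
\end{equation}

Let $\omega_1,\ldots,\omega_g$ be a basis for $L$ over $F(t)$, and substitute
\begin{equation}\label{tsen}
x_i=\sum_{\mu=1}^{g}\sum_{\nu=0}^{T-1}\xi_{i\mu\nu}\,\omega_\mu t^\nu
\qquad(1\le i\le n).
\end{equation}
We clear denominators and equate the coefficients of the elements
$\omega_\mu t^\nu$ to zero. Each equation $f_i=0$ then becomes a system of at
most $gd_iT+O(1)$ forms of degree $d_i$ over $F$, in the $ngT$ variables
$\xi_{i\mu\nu}$. The degrees total at most $geT+O(1)$, which is less than
$ngT$ for large $T$. We apply Theorem \ref{geom} over $F$, taking $\ell=2$ if
the $d_i$ are odd, and obtain an absolutely irreducible cone $Y$ of positive
dimension.

Substituting the generic point of $Y$ into (\ref{tsen}) produces a point of
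$X$ over the function field $L(Y)$. It is non-zero, since $L$ and $F(Y)$ are
linearly disjoint over $F$. Let $U$ be the stratum in which it lies. The
field $L(Y)$ is regular over $L$, and hence over $k$, so that $U$ is
absolutely irreducible. Moreover (\ref{tsen}) maps a non-empty open subset
$Y^0$ of $Y$, defined over $L$, into $U$.

Since $\kappa_j$ is pseudo algebraically closed, $Y(\kappa_j)$ is Zariski
dense in $Y$, and it remains dense when we extend scalars to
$\kappa_j((\pi))$. It therefore meets $Y^0$, whence $U$ has a point over
$\kappa_j((\pi))$. By (\ref{empty}) we see that $U$ is none of the $U_j$.
Thus $U$ has a point in every extension of type $0$.

Finally suppose that the $d_i$ are odd and that $E\supseteq k$ is real closed.
Let $E'$ be a real closure of $E(\bu,t)$, so that $F\subseteq L\subseteq E'$.
The cone $Y$ has a smooth point of odd degree over $F$, and hence a smooth
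point over $E'$. It follows that $Y^0(E')$ and $U(E')$ are non-empty. By
Tarski's principle $U(E)$ is non-empty too, and Lemma \ref{zero} is proved.
\bigskip

It remains to establish Theorem \ref{geom}. We may discard any forms which
vanish identically. Let $K\subseteq\kb$ be the fixed field of a Sylow
pro-$\ell$ subgroup of $\Gal(\kb/k)$. Then $K$ is infinite, its finite
extensions have $\ell$-power degree, and its finite subextensions have degree
prime to $\ell$ over $k$. It will be enough to find $Y$ with $Y(K)$ dense.

We work with {\em arcs}, meaning vectors $\y\in\kb[[t]]^n$. Regard
$J_N=(\kb[t]/t^N)^n$ as an affine space of dimension $nN$. A set $C$ of arcs
will be called {\em admissible} if, for some $N$, it is the inverse image of an
absolutely irreducible cone in $J_N$ which is defined over $K$ and has degree
prime to $\ell$. Here the cone $\{\mathbf{0}\}$ has degree 1. The codimension
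and degree of the cone do not change when $N$ is increased, and we denote them
by $\codim C$ and $\deg C$. For $h\in\kb[\x]$ we put
\[v_C(h)=\min_{\y\in C}\,\ord_t h(\y).\]
This is finite for $h\not=0$, and irreducibility shows that
$v_C(hh')=v_C(h)+v_C(h')$. For a closed set $Z\subseteq\A^n$ we write $v_C(Z)$
for the minimum of $v_C$ on the ideal $I(Z)\subseteq\kb[\x]$. We need two ways
of making new admissible sets.

\begin{lemma}\label{cut}
Let $C$ be admissible, let $h\in K[\x]$ be a form of degree prime to $\ell$,
and let $a\ge 0$ be an integer. Then there is an admissible $C'\subseteq C$
with
\[\codim C'\le\codim C+a\quad\mbox{and}\quad v_{C'}(h)\ge v_C(h)+a.\]
\end{lemma}

\begin{lemma}\label{collide}
Let $C$ be admissible, with distinct conjugates $C_1,\ldots,C_g$ over $k$, and
let $H\subset\kb[\x]$ be a finite set of non-zero polynomials. Then there is an
admissible $C^*$ with $\codim C^*=g\codim C$ and
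\[v_{C^*}(h)\ge v_{C_1}(h)+\ldots+v_{C_g}(h)\qquad(h\in H).\]
\end{lemma}

To deduce the theorem, let $\gamma(m)$ be the least codimension of an
admissible $C$ with $v_C(f_i)\ge m$ for all $i$. Lemma \ref{cut} shows that
$\gamma(m)\le rm$, and we set
\[c=\liminf_{m\rightarrow\infty}\gamma(m)/m.\]
A sequence of pairs $(C,m)$, with $C$ admissible, will be called
{\em extremal} if $v_C(f_i)\ge m$ for all $i$, while $m\rightarrow\infty$ and
$(\codim C)/m\rightarrow c$. A closed set $Z$ is a {\em centre} if
$v_C(Z)\gg m$ along some extremal sequence. The empty set is not a centre,
but $X$ is one, by the Nullstellensatz. We choose $Y\subseteq X$ to be minimal
among the centres which are cones defined over $k$, and verify the three
required properties in turn.

We first show that $Y$ is absolutely irreducible. The product of the ideals of
its components over $\kb$ lies in $I(Y)$. Hence, on passing to a subsequence,
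we find that some component $Z$ is a centre. Let $Z_1,\ldots,Z_s$ be the
distinct conjugates of $Z$, and let $(C,m)$ run over an extremal sequence with
$v_C(Z)\gg m$. The automorphisms $\sigma\in\Gal(\kb/k)$ with $\sigma Z=Z_j$
form a set of Haar measure $1/s$, and those with $\sigma C=C_i$ form a set of
measure $1/g$. Thus, for each $j$, at least $g/s$ of the conjugates $C_i$ have
$v_{C_i}(Z_j)=v_C(Z)$. We apply Lemma \ref{collide}, taking $H$ to consist of
the $f_i$ together with generators for the ideals $I(Z_j)$. The pairs
$(C^*,gm)$ then form an extremal sequence, and
\[v_{C^*}(Z_j)\ge\frac{g}{s}\,v_C(Z)\gg gm\qquad(1\le j\le s).\]
The integer $g$ may vary along the sequence, but the implied constant does
not. By the Nullstellensatz $Z_1\cap\ldots\cap Z_s$ is a centre. It is a cone
defined over $k$ and contained in $Z\subseteq Y$, so that $Y=Z$ by minimality.

We turn to the dimension, $D$ say, of $Y$. Since $K$ is infinite there are
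linear forms $L_1,\ldots,L_D$ over $K$ whose only common zero on $Y$ is the
origin. Write $\mathfrak{m}=(x_1,\ldots,x_n)$. As $I(Y)$ is homogeneous, there
is an integer $A\ge 1$ for which
\begin{equation}\label{null}
\mathfrak{m}^A\subseteq I(Y)+(L_1,\ldots,L_D)\mathfrak{m}^{A-1}.
\end{equation}
Take an extremal sequence with $v_C(Y)\gg m$ and put $a=[v_C(Y)/A]$, so that
$a\gg m$ for large $m$. Lemma \ref{cut} provides an admissible $C'\subseteq C$
with $\codim C'\le\codim C+Da$ and $v_{C'}(L_j)\ge a$ for every $j$. If
$\mu=\min_i v_{C'}(x_i)$ then (\ref{null}) yields
\[A\mu\ge\min\{Aa,\;a+(A-1)\mu\},\]
whence $\mu\ge a$. We may therefore write $C'=t^aC''$. Here $C''$ is
admissible, with
\[\codim C''=\codim C'-na\quad\mbox{and}\quad v_{C''}(f_i)\ge m-d_ia.\]
By Lemma \ref{cut} we can restore the order of each $f_i$ to at least $m$, at
a cost of $d_ia$ in the codimension. Thus
\[\gamma(m)\le\codim C-(n-d-D)a.\]
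If $D<n-d$ this contradicts the definition of $c$. Hence $D\ge n-d$.

Lastly, suppose that $Y(K)$ is not dense in $Y$. Its closure is a cone, and
the union of the finitely many conjugates of that closure is a cone
$Y'\subsetneq Y$ defined over $k$. A field whose absolute Galois group is a
pro-$\ell$ group is large, see \cite{CT} and \cite{Jar}. By
\cite[Proposition 1.1]{Pop} this means that any variety over $K$ with a point
over $K((t))$ has a point over $K$. Applying this to $Y\setminus Y'$ we find
that
\begin{equation}\label{arcs}
Y(K[[t]])=Y'(K[[t]]).
\end{equation}

If $C$ is admissible and $N$ is large, the $K$-points are dense in the
corresponding cone in $J_N$. Indeed, a sufficiently general affine linear
space over $K$ of complementary dimension meets this cone in exactly $\deg C$
points, all outside any given proper closed subset. The orbits of
$\Gal(\kb/K)$ on these points have $\ell$-power size, and $\ell\nmid\deg C$, so
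that one of the points is defined over $K$.

Let $A'$ be Greenberg's constant for a set of generators of $I(Y)$ over $K$,
and put $j=[v_C(Y)/A']$. By (\ref{arcs}), each arc in $C\cap K[[t]]^n$ is
congruent modulo $t^j$ to an arc on $Y'$. Thus every $h\in I(Y')$ vanishes to
order at least $j$ on such arcs, and by density on the whole of $C$. This shows
that $v_C(Y')\ge[v_C(Y)/A']$ for every admissible $C$. Hence $Y'$ is a centre,
contrary to the minimality of $Y$. Theorem \ref{geom} follows.
\bigskip

We conclude by proving Lemmas \ref{cut} and \ref{collide}. Both depend on the
following remark. Suppose that a subscheme of $J_N$, given by a proper
homogeneous ideal over $K$, has degree prime to $\ell$. This degree is the sum
of the degrees of the components of maximal dimension over $\kb$, counted with
multiplicity. The group $\Gal(\kb/K)$ permutes these components in orbits of
$\ell$-power size. Hence one of them is defined over $K$ and has degree prime
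to $\ell$, and so defines an admissible set.

For Lemma \ref{cut} it suffices to treat $a=1$ and $h\not=0$. Put $m=v_C(h)$
and take $N>m$ large. The coefficient of $t^m$ in $h(\y)$ is a form on $J_N$,
defined over $K$ and of the same degree as $h$. It does not vanish identically
on the cone defining $C$. It therefore cuts out on that cone a subscheme of
codimension one and degree $\deg h\cdot\deg C$, to which the remark applies.

For Lemma \ref{collide} we place the conjugates of $C$ at distinct points of
the $t$-line, and then let the points come together. Take $N$ so large that
the $C_i$ come from cones in $J_N$, which we also call $C_i$, and so that
$v_{C_i}(h)\le N$ for all $i$ and all $h\in H$. Let $k(\theta)$ be the field of
definition of $C$, and let $\theta_i$ be the conjugate of $\theta$
corresponding to $C_i$. We identify $J_{gN}$ with the space of vectors $\y(t)$
of polynomials of degree less than $gN$. For $\lambda\not=0$ the Chinese
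Remainder Theorem shows that
\[\y(t)\mapsto\big(\y(\lambda\theta_i+t)\bmod t^N\big)_{1\le i\le g}\]
is a linear isomorphism from $J_{gN}$ to $J_N^g$. Let $V_\lambda$ be the
inverse image of $C_1\times\ldots\times C_g$. This is an irreducible cone of
codimension $g\codim C$ and degree $(\deg C)^g$.

Let $V\subseteq\A^1\times J_{gN}$ be the closure of the set of pairs
$(\lambda,\y)$ with $\lambda\not=0$ and $\y\in V_\lambda$. The Galois group
permutes the pairs $(\theta_i,C_i)$, so that $V$ is defined over $k$. Its
coordinate ring is graded by the degree in $\y$, and each graded piece is a
finitely generated torsion-free module over $\kb[\lambda]$, and hence is free.
The fibre $V_0$ over $\lambda=0$ therefore has the same Hilbert function as the
$V_\lambda$. In particular it has codimension $g\codim C$ and degree prime to
$\ell$. We take $C^*$ to be the admissible set which the remark produces from
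$V_0$.

Now let $h\in H$ and write $m_i=v_{C_i}(h)$. For $\lambda\not=0$ and
$\y\in V_\lambda$ we have
\[\prod_{i=1}^{g}(t-\lambda\theta_i)^{m_i}\;\Big|\;h(\y(t))\]
in $\kb[t]$. The divisor is monic in $t$, so that this is a closed condition on
$(\lambda,\y)$, and it continues to hold on $V_0$. Thus $h(\y(t))$ is divisible
by $t^{m_1+\ldots+m_g}$ for all $\y\in V_0$. Since $m_1+\ldots+m_g\le gN$, this
depends only on $\y$ modulo $t^{gN}$, and so holds for every arc in $C^*$.
This proves the lemma.

\begin{thebibliography}{99}

\bibitem{ArKa} G.I. Arkhipov and A.A. Karatsuba, Local representation of zero
by a form, {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 45 (1981), 948--961.

\bibitem{Ax} J. Ax, The elementary theory of finite fields, {\em Ann. of
Math.}, 88 (1968), 239--271.

\bibitem{AK} J. Ax and S. Kochen, Diophantine problems over local fields. I,
{\em Amer. J. Math.}, 87 (1965), 605--630.

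\bibitem{BBGW} D. Bonolis, T. Browning, J. Glas and V.Y. Wang, The
Artin--Davenport conjecture on cubic forms, arXiv:2610.08226.

\bibitem{Chev} C. Chevalley, D\'emonstration d'une hypoth\`ese de M. Artin,
{\em Abh. Math. Sem. Univ. Hamburg}, 11 (1935), 73--75.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, Rational connectedness and Galois
covers of the projective line, {\em Ann. of Math.}, 151 (2000), 359--373.

\bibitem{DJL} J. Denef, M. Jarden and D.J. Lewis, On Ax-fields which are
$C_i$, {\em Quart. J. Math. Oxford}, 34 (1983), 21--36.

\bibitem{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, Contact loci in
arc spaces, {\em Compos. Math.}, 140 (2004), 1229--1244.

\bibitem{GHMS} T. Graber, J. Harris, B. Mazur and J. Starr, Rational
connectivity and sections of families over curves, {\em Ann. Sci. \'Ecole
Norm. Sup.}, 38 (2005), 671--692.

\bibitem{Gr} M.J. Greenberg, Rational points in Henselian discrete valuation
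rings, {\em Publ. Math. IH\'ES}, 31 (1966), 59--64.

\bibitem{HB} D.R. Heath-Brown, A note on the Chevalley--Warning theorems,
arXiv:1009.3764.

\bibitem{HX} A. Hogadi and C. Xu, Degenerations of rationally connected
varieties, {\em Trans. Amer. Math. Soc.}, 361 (2009), 3931--3949.

\bibitem{Jar} M. Jarden, On ample fields, {\em Arch. Math.}, 80 (2003),
475--477.

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many
variables, arXiv:2611.40098.

\bibitem{Kol} J. Koll\'ar, A conjecture of Ax and degenerations of Fano
varieties, {\em Israel J. Math.}, 162 (2007), 235--251.

\bibitem{Lang} S. Lang, The theory of real places, {\em Ann. of Math.}, 57
(1953), 378--391.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite
fields, {\em Amer. J. Math.}, 76 (1954), 819--827.

\bibitem{MB} L. Moret-Bailly, Groupes de Picard et probl\`emes de Skolem. II,
{\em Ann. Sci. \'Ecole Norm. Sup.}, 22 (1989), 181--194.

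\bibitem{Pop} F. Pop, Embedding problems over large fields, {\em Ann. of
Math.}, 144 (1996), 1--34.

\bibitem{Starr} J.M. Starr, Degenerations of rationally connected varieties
and PAC fields, arXiv:math/0602649.

\bibitem{Ter} G. Terjanian, Un contre-exemple \`a une conjecture d'Artin,
{\em C. R. Acad. Sci. Paris S\'er. A}, 262 (1966), 612.

\bibitem{Warn} E. Warning, Bemerkung zur vorstehenden Arbeit von Herrn
Chevalley, {\em Abh. Math. Sem. Univ. Hamburg}, 11 (1935), 76--83.

\bibitem{Wit} O. Wittenberg, Sur une conjecture de Kato et Kuzumaki concernant
les hypersurfaces de Fano, {\em Duke Math. J.}, 164 (2015), 2185--2211.

\bibitem{XZ} C. Xu and Z. Zhuang, Uniqueness of the minimizer of the
normalized volume function, {\em Camb. J. Math.}, 9 (2021), 149--176.

\end{thebibliography}

\end{document}
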